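\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bU}{\mathbf U}\newcommand{\bB}{\mathbf B}
\newcommand{\ba}{\mathbf a}\newcommand{\bp}{\mathbf p}\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\newcommand{\tn}{\widetilde\nabla}\newcommand{\Da}{\Delta_{\mathbf a}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

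\begin{document}
\title[Steady MHD flow past a finite plate]{Validity of the Prandtl ansatz for steady sub-Alfv\'enic MHD flow past a finite flat plate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Keywords}: Prandtl boundary layer; steady magnetohydrodynamics; exterior problem; upstream wake; drag.}
\thanks{{\it AMS Subject Classification}: 76D10, 76W05, 35Q35}

\begin{abstract}
We justify Prandtl's boundary layer theory for two dimensional steady MHD flow past a finite plate at rest, with the no-slip condition. The only data are a uniform velocity and a uniform magnetic field at infinity, both parallel to the plate. For every Alfv\'en number $0<A<1$, and magnetic Prandtl number equal or close to one, we construct solutions that are approximated by boundary layer profiles uniformly on the whole plane as the diffusion $\epsilon$ tends to zero. The approximation covers the leading edge, the trailing edge, and two wakes, one of which extends upstream. The drag is exactly of order $\sqrt\epsilon$. For small $A$ the result holds for every magnetic Prandtl number, and the leading drag coefficient is computed.
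\end{abstract}
\maketitle

\section{Introduction}
This paper studies the high Reynolds number limit of a steady, incompressible, electrically conducting flow past the plate $\Sigma=[-1,1]\times\{0\}$. The velocity $\bU=(U,V)$, the magnetic field $\bB=(H,G)$ and the total pressure $P$ satisfy, for $(X,Y)\in\R^2\setminus\Sigma$,
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\bU\cdot\nabla\bU-\bB\cdot\nabla\bB+\nabla P=\nu\epsilon\Delta\bU,\\
&\bU\cdot\nabla\bB-\bB\cdot\nabla\bU=\epsilon\Delta\bB,\qquad \dv\bU=\dv\bB=0.
\end{aligned}\right.
\end{equation}
Here $\epsilon$ is the resistivity and $\nu>0$ is the magnetic Prandtl number. The plate is at rest and perfectly conducting, and both fields are uniform far away:
\begin{equation}\label{bc}
(U,V,\partial_YH,G)|_\Sigma=0,\qquad \bU\to(A,0),\quad \bB\to(1,0)\quad\text{at infinity}.
\end{equation}
The constant $A$ is the Alfv\'en number, and the flow is \emph{sub-Alfv\'enic} if $A<1$. We look for symmetric solutions: $U,H$ are even in $Y$ and $V,G$ are odd. The drag is
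\[
\mathcal D_\epsilon=-\iint\big((\bU\cdot\nabla\bU-\bB\cdot\nabla\bB)\cdot\mathbf W+\nu\epsilon\nabla\bU:\nabla\mathbf W\big),
\]
where $\mathbf W$ is any smooth, compactly supported, solenoidal field equal to $(1,0)$ near $\Sigma$. This is the weak form of $2\nu\epsilon\int_{-1}^1\partial_YU(X,0+)\,dX$.

\subsection{The boundary layer problem}
Let $I=(-1,1)$. In the fast variables $x=X$, $y=Y/\sqrt\epsilon$, Prandtl's ansatz leads to the following problem on $\R\times\R_+$:
\begin{equation}\label{pr}
\left\{\begin{aligned}
&uu_x+vu_y-hh_x-gh_y=\nu u_{yy},\\
&uh_x+vh_y-hu_x-gu_y=h_{yy},\qquad u_x+v_y=h_x+g_y=0,\\
&(v,g,h_y)|_{y=0}=0,\qquad u(x,0)=0\ \ (x\in I),\qquad u_y(x,0)=0\ \ (|x|>1),\\
&(u,h)\to(A,1)\quad\text{at infinity}.
\end{aligned}\right.
\end{equation}
We understand \eqref{pr} in the weak sense of Subsection \ref{sol}. It has no initial data. Where $|u|<h$, one Alfv\'en wave travels upstream, so $x$ cannot play the role of time.

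\subsection{Main results and comments}

\begin{theorem}\label{T1}
Let $0<A<1$. There are $\varrho>0$ and $C>0$, depending only on $A$, such that the following holds whenever $|\nu-1|\le\varrho$.

\emph{(i)} Problem \eqref{pr} has a nonempty set $\mathcal P$ of continuous solutions $(u,h)$ with $\inf(h-|u|)>0$, which is compact in the uniform norm. For each $0<\epsilon\le\varrho^2$, problem \eqref{mhd}--\eqref{bc} has a symmetric solution in $C(\R^2)\cap H^1_{loc}(\R^2)$, smooth off $\Sigma$, such that
\begin{equation}\label{conv}
\inf_{(u,h)\in\mathcal P}\ \sup_{\R^2}\Big|(U,H)(X,Y)-(u,h)\Big(X,\frac{|Y|}{\sqrt\epsilon}\Big)\Big|+\sup_{\R^2}|(V,G)|\longrightarrow0\quad\text{as }\epsilon\to0.
\end{equation}

\emph{(ii)} $C^{-1}\sqrt\epsilon\le\mathcal D_\epsilon\le C\sqrt\epsilon$. Every sequence $\epsilon_n\to0$ has a subsequence along which \eqref{conv} holds with a single profile and $\mathcal D_\epsilon/\sqrt\epsilon$ tends to the drag $2\nu\int_Iu_y(x,0)\,dx$ of that profile.

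\emph{(iii)} If $\nu=1$, every profile in $\mathcal P$ satisfies $1-A\le h\pm u\le1+A$, and
\[
h-u\equiv1-A\ \ (x\le-1),\qquad h+u\equiv1+A\ \ (x\ge1),\qquad 0<u<A\ \ (|x|>1).
\]
\end{theorem}

\begin{theorem}\label{T2}
For every $\nu>0$ there is $A_0>0$ with the following property. If $0<A\le A_0$, then \eqref{mhd}--\eqref{bc} has a solution as above for all $0<\epsilon\le1$, and \eqref{conv} holds for the whole family with a single profile. Moreover
\[
\lim_{\epsilon\to0}\frac{\mathcal D_\epsilon}{\sqrt\epsilon}=2\sqrt2\,\frac{\Gamma(3/4)}{\Gamma(5/4)}\,\nu^{3/4}A+O(A^2).
\]
\end{theorem}

\begin{remark}
Ding, Lin and Xie \cite{DLX} assume that the velocity exceeds the magnetic field, and they ask whether this is essential. Theorem \ref{T1} shows that the ansatz survives in the opposite regime. What is lost is the formulation as an evolution in $x$. By (iii), the flow ahead of the plate is already changed at leading order.
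\end{remark}

\begin{remark}
We prove no rate in \eqref{conv}. Outside the range of Theorem \ref{T2} we do not know whether the profile is unique, which is why a set $\mathcal P$ appears. The case $A\ge1$ is not treated, nor is the case in which $A$ is not small and $\nu$ is far from $1$.
\end{remark}

We now recall earlier work. For the steady Navier--Stokes equations, Guo and Nguyen \cite{GN} justified the Prandtl expansion over a short moving wall. Walls at rest were treated in \cite{GI,GZ}, and Iyer and Masmoudi \cite{IM} obtained a result global in $x$. In these papers the flow enters through a line on which a smooth boundary layer is prescribed. Forced periodic flows were studied in \cite{GM}, and flows in a disk with a moving boundary in \cite{FGLT}.

For unsteady MHD, Liu, Xie and Yang \cite{LXY1,LXY2} showed that a nonvanishing tangential field stabilizes the layer. The steady theory was begun in \cite{DLX} for a short moving wall and a weak field. It was extended to non-shear flows and to unbounded $x$ in \cite{DJL1,DJL2}, still with a moving wall. Liu, Yang and Zhang \cite{LYZ} treated sub-Alfv\'enic shear layers on a wall at rest. Their flows are periodic and sustained by a force, and the period or the amplitude of the layer must be small. Gao, Lin and Zhao \cite{GLZ} treated small perturbations of a rigid rotation in a disk.

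The flat plate problem with an aligned field goes back to Greenspan and Carrier \cite{GC}. The upstream wake and the drag were studied by linearization \cite{Gr,Ha}, and Reuter and Stewartson \cite{RS} showed that the self-similar layer on a semi-infinite plate does not exist for $A<1$. We know of no published justification of the ansatz, with or without a magnetic field, for a steady no-slip flow past a whole body including its edges.

Our proof differs from the usual construction of correctors in four respects.

(a) We write the \emph{full} system in the coordinates given by the magnetic flux function. Such coordinates are known for the boundary layer equations \cite{LXY1,HLY}. For the full system they remove the loss of derivatives exactly. The principal part is then coercive when $h^2-u^2>0$, a mechanism found for shear flows in \cite{LYZ}.

(b) We gain $\theta<\frac12$ tangential derivatives over the energy space, up to the edges and uniformly in $\epsilon$. Any $\theta>\frac14$ controls the nonlinearity. We use one-sided multipliers from Wiener--Hopf theory \cite{Es} and the Hilbert transform multiplier of Kaplan \cite{Ka}. The key point is that the non-symmetric part of the operator is proportional to $u$, and so vanishes at the edges.

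(c) For $\nu=1$ the Els\"asser variables $h\pm u$ of \cite{El} solve a backward and a forward parabolic equation. Across the plate they join into one scalar function. This gives a maximum principle and a priori bounds for every $A<1$.

(d) An exact energy identity turns weak convergence into strong convergence, and a degree argument gives the solutions. No non-degeneracy of the profile is needed.

Section \ref{S2} reformulates the problem and states the bounds on the profiles. Section \ref{S3} proves the two theorems. The proofs of three estimates are deferred to Appendices \ref{A}--\ref{C}.

\section{Reformulation and boundary layer profiles}\label{S2}

\subsection{Flux coordinates}
Put $\delta=\sqrt\epsilon$, $\tn=(\delta\partial_x,\partial_y)$, $\widetilde\Delta=\tn\cdot\tn$ and $\{\varphi,\cdot\}=\varphi_y\partial_x-\varphi_x\partial_y$. Write $\bU=(\varphi_y,-\delta\varphi_x)$ and $\bB=(\psi_y,-\delta\psi_x)$ with $\varphi,\psi$ odd in $y$. Let $\omega=\widetilde\Delta\varphi$ and $j=\widetilde\Delta\psi$. We shall solve $\{\varphi,\psi\}=j$ in $\R^2$, together with
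\begin{equation}\label{weak}
N[\zeta]:=\iint\Big(\big(\{\varphi,\tn\varphi\}-\{\psi,\tn\psi\}\big)\cdot\tn\zeta+\nu\omega\widetilde\Delta\zeta\Big)dx\,dy=0
\end{equation}
for odd $\zeta$ with $\zeta_y(\cdot,0)=0$ on $I$. For $\delta=0$ these equations are the weak form of \eqref{pr}.

Suppose $h=\psi_y>0$, and take $(x,s)$ with $s=\psi$ as coordinates. The unknowns become $\varphi(x,s)$ and $y(x,s)$. Let $D$ be the $x$-derivative at fixed $s$. From now on $\nabla=(\delta D,\partial_s)$, and
\begin{gather*}
\Phi=(\phi,\eta)=(\varphi-As,\ y-s),\qquad \bp=\nabla(\varphi,y),\\
q=\varphi_s,\qquad r=y_s=1/h,\qquad u=qh.
\end{gather*}
Then $dx\,dy=r\,dx\,ds$, $\{\psi,\cdot\}=hD$ and $\{\varphi,\cdot\}=uD-hD\phi\,\partial_s$. Also
\[
\tn=\bM\nabla,\qquad \bM=\begin{pmatrix}1&-h\delta D\eta\\0&h\end{pmatrix},\qquad \widetilde\Delta=\Da+j\partial_s,
\]
where $\ba=\bM^T\bM$ and $\Da=\ba:\nabla^2$. Since $\widetilde\Delta y=0$,
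\begin{equation}\label{wj}
j=-h\Da\eta,\qquad \omega=\Da\phi-u\Da\eta .
\end{equation}
The induction equation therefore reads
\begin{equation}\label{N2}
\cN_2(\Phi):=D\phi-\Da\eta=0 .
\end{equation}
Differentiate $\bM\nabla y=(0,1)$ and use that the first column of $\bM$ is constant. This gives
\[
D\tn\psi=-h\bM\nabla D\eta,\qquad D\tn\varphi=\bM\nabla D\phi-u\bM\nabla D\eta.
\]
Insert these into \eqref{weak}, and integrate the term $q\ba\nabla D\phi\cdot\nabla\zeta$ by parts. With all integrals now in $dx\,ds$, we obtain
\begin{equation}\label{NN}
N[\zeta]=\cN_1(\Phi)[\zeta]+\nu\iint\cN_2(\Phi)\,(q\Da\zeta+\omega\zeta_s),
\end{equation}
where
\begin{gather}
\cN_1(\Phi)[\zeta]=\la\beta\ba\nabla D\eta,\nabla\zeta\ra+\iint(\mu\Da\phi-\alpha D\phi)\Da\zeta+Q(\Phi)[\zeta],\label{N1}\\
\beta=h(1-q^2),\qquad\mu=\nu r,\qquad\alpha=(1+\nu)q,\notag\\
Q(\Phi)[\zeta]=-\iint D\phi\,\big(\dv(q\ba)\cdot\nabla\zeta+\partial_s(\bM\nabla\varphi)\cdot\bM\nabla\zeta+\nu\omega\zeta_s\big).\notag
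\end{gather}
Here $\dv=\nabla\cdot$. All coefficients are polynomials in $\bp$ and $1/r$. The integrand of $Q$ is $D\phi$ times a bilinear form in $(\nabla\bp,\nabla\zeta)$ with coefficients of this kind.

\subsection{Function spaces}
Fix $\theta\in(\frac14,\frac12)$. Constants are independent of $\delta\in[0,1]$. We write $\xi$ for the frequency in $x$, and $|D|$, $\la D\ra$, $\cH$ for the multipliers $|\xi|$, $(1+\xi^2)^{1/2}$, $i\operatorname{sgn}\xi$. Set
\begin{gather*}
\|g\|_\sigma=\|\la D\ra^\sigma g\|_{L^2(\R^2)},\qquad [v]_\sigma=\||D|^{\frac12}v\|_\sigma+\|v_s\|_\sigma,\\
\|\Phi\|_{\cX^\sigma}=\|\nabla^2\Phi\|_\sigma+\|D\phi\|_\sigma+\||D|^{\frac12}\nabla\eta\|_\sigma,\qquad
\|\zeta\|_{\cZ^\sigma}=\|\nabla^2\zeta\|_\sigma+\||D|^{\frac12}\nabla\zeta\|_\sigma .
\end{gather*}
Let $E^\sigma$ be the completion of $C_c^\infty$ under $[\cdot]_\sigma$. Let $\cX^\sigma$ and $\cZ^\sigma$ be the completions of the $C_c^\infty$ functions that are odd in $s$. These are weighted $L^2$ spaces on the Fourier side. Since $\||D|^{1/2}\nabla\phi\|_\sigma^2\lesssim\|D\phi\|_\sigma\|\nabla^2\phi\|_\sigma$, we have $[\nabla\Phi]_\sigma\lesssim\|\Phi\|_{\cX^\sigma}$.

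Coefficients will lie in the closure $\cA$ of $\R+C_c^\infty$ under the norm
\[
\|c\|_{\cA}=\|c\|_{L^\infty}+\sup_s\|c(\cdot,s)\|_{\dot H^{1/2}}+\Big(\int\|c(\cdot+\tau,\cdot)-c\|_{L^3(\R^2)}^2\frac{d\tau}{\tau^2}\Big)^{1/2}.
\]
This is a Banach algebra, in which every $c$ with $\inf c>0$ is invertible.

\begin{lemma}\label{prod}
\emph{(i)} $\|v\|_{L^6}+\sup_s\|v(\cdot,s)\|_{L^4}\lesssim[v]_0$. For some $\vartheta\in(0,1)$,
\begin{equation}\label{interp}
\|v\|_\cA\lesssim\|v_s\|_0^{\vartheta}\,[v]_\theta^{1-\vartheta}.
\end{equation}
Elements of $E^\theta$ vanish at infinity and are $C^{\theta-1/4}$ in $x$, uniformly in $s$. Bounded subsets of $E^\theta$ are equicontinuous.

\emph{(ii)} For $|\sigma|<\frac12$ we have $\|cg\|_\sigma\lesssim\|c\|_\cA\|g\|_\sigma$. For $\sigma\in\{0,\theta\}$ we have $|\la cDv,z\ra|\lesssim\|c\|_\cA[v]_\sigma[z]_{-\sigma}$.

\emph{(iii)} With $\theta_1=\frac\theta2+\frac18<\theta$, we have $|\iint g_1g_2z|\lesssim\|g_1\|_{\theta_1}\|g_2\|_{\theta_1}[z]_{-\theta}$.

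\emph{(iv)} A smooth function of elements of $E^\theta$ lies in $\R+E^\theta$ and is a multiplier on $E^0$.
\end{lemma}
The proof is in Appendix \ref{C}.

Let $\gamma\zeta=\zeta_s|_{s=0}$ and $\lambda=(|\xi|+\delta^2\xi^2)^{1/2}$. Let $Tg$ have Fourier transform $\hat g(\xi)\,se^{-\lambda|s|}$, so that $\gamma Tg=g$. Plancherel's theorem and $|v(0)|^2\le\|v\|_{L^2}\|v'\|_{L^2}$ give
\begin{equation}\label{trace}
\begin{aligned}
\int\lambda\la\xi\ra^{2\sigma}|\widehat{\gamma\zeta}|^2&\lesssim\|\zeta\|_{\cZ^\sigma}\|\nabla^2\zeta\|_\sigma,\\
\|Tg\|^2_{\cZ^\sigma}+\|DTg\|_\sigma^2&\lesssim\int\lambda\la\xi\ra^{2\sigma}|\hat g|^2 .
\end{aligned}
\end{equation}
Let $\mathring\cX^\sigma$ and $\mathring\cZ^\sigma$ be the subspaces on which $\gamma\phi$, respectively $\gamma\zeta$, vanishes on $I$. Put
\[
\cY^\sigma=(\mathring\cZ^{-\sigma})^*\times\{F_2\text{ odd}:\ \|F_2\|_\sigma<\infty\}.
\]
By dilation in $x$, a trace vanishing on $I$ is a limit of traces vanishing near $\bar I$. Hence a bounded functional on $\cZ^{-\sigma}$ annihilates $\mathring\cZ^{-\sigma}$ exactly when it has the form $\la f,\gamma\zeta\ra$ with $\operatorname{supp}f\subset\bar I$.

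We also need Bernstein's inequality. If the eigenvalues of $\ba$ are at least $c>0$, then $(\Da v)^2\ge c^2|\nabla^2v|^2+2\det\ba\det\nabla^2v$, as one sees by diagonalizing $\ba$. Dividing by $\det\ba$ and integrating gives, for bounded $\ba$,
\begin{equation}\label{bern}
\|\nabla^2v\|_0\lesssim\|\Da v\|_0 .
\end{equation}

\subsection{Solutions, force and energy}\label{sol}
Call $\Phi\in\cX^\theta$ \emph{sub-Alfv\'enic} if $\inf r>0$ and $\sup|q|<1$. By Lemma \ref{prod}, $\cN=(\cN_1,\cN_2)$ is a smooth function of $(A,\Phi)$ on this open set, with values in $\cY^\theta$. Its derivatives are bounded uniformly in $\delta$ in terms of $\|\Phi\|_{\cX^\theta}$ and $\inf r$.

A \emph{solution} with parameters $(A,\delta,\nu)$ is a sub-Alfv\'enic $\Phi$ such that $\gamma\phi=-A$ on $I$ and $\cN(\Phi)=0$ in $\cY^\theta$. For $\delta=0$ this is our definition of a solution of \eqref{pr}. We fix an odd $\Phi_*=(\phi_*,0)\in C_c^\infty$ with $\gamma\phi_*=-1$ on $I$. Then $\Phi-A\Phi_*\in\mathring\cX^\theta$ for every solution.

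If $\delta>0$, a solution gives a solution of \eqref{mhd}--\eqref{bc}, for the following reasons. The map $(x,s)\mapsto(x,y)$ is a bi-Lipschitz $C^1$ diffeomorphism of class $H^2_{loc}$. So $\bU,\bB$ are continuous, lie in $H^1_{loc}$ and have the right limits, and $\bU=0$ on $\Sigma$. Smooth odd test functions of $(x,y)$ pull back to $\cZ^0$, and even ones contribute nothing to \eqref{weak}. Thus the momentum equation holds weakly off $\Sigma$, and the solution is smooth there by elliptic regularity. Finally, $\widetilde\Delta\psi=\{\varphi,\psi\}$ gives $\psi\in C^2(\R^2)$. Since $\psi$ is odd, $G=\partial_YH=0$ on the axis.

Every solution has a force $f$, supported in $\bar I$, with $\cN_1(\Phi)[\zeta]=\la f,\gamma\zeta\ra$. Since $\lambda\lesssim\la\xi\ra$, \eqref{trace} bounds $f$ in $H^{\theta-1/2}(\R)$ uniformly in $\delta$. Taking $\zeta=y$ near the plate gives $\mathcal D_\epsilon=-\delta\la f,r\ra$. For $\delta=0$, the drag of the profile means $-\la f,r\ra$.

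For $\Phi\in C_c^\infty$, integration by parts in $(x,y)$ gives
\[
N[\varphi-Ay]=\iint\big(\nu\omega^2+j\{\varphi,\psi\}\big)\,dx\,dy.
\]
Written in flux coordinates by means of \eqref{NN}, both sides are continuous on $\cX^\theta$. So the identity holds for all sub-Alfv\'enic $\Phi$. For a solution it becomes
\begin{equation}\label{energy}
\cE:=\iint r(\nu\omega^2+j^2)=-A\la f,r\ra,\qquad\text{so that}\quad A\mathcal D_\epsilon=\sqrt\epsilon\,\cE .
\end{equation}

\subsection{Boundary layer profiles}
\begin{proposition}\label{apriori}
For every $A_1\in(0,1)$ there are $\theta\in(\frac38,\frac12)$ and $K_0$ with the following property. Every solution with $\delta=0$, $\nu=1$ and $0\le A\le A_1$ satisfies $\|\Phi\|_{\cX^\theta}\le K_0$ and $1-A\le h\pm u\le1+A$. If $A>0$, it has all the properties in Theorem \ref{T1}\emph{(iii)}.
\end{proposition}
The proof is in Appendix \ref{A}. The pointwise bounds imply $r\ge\frac12$ and $|q|\le A$.

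\section{Convergence estimates: proof of the main theorems}\label{S3}

\subsection{Linear stability estimates}
We call $\fc=(\ba,\beta,\mu,\alpha)$ \emph{admissible} if:
\begin{itemize}
\item its entries lie in $\cA$, with $\ba^{12}=\ba^{21}$ odd in $s$ and the others even;
\item $\ba$, $\beta$ and $\mu$ are uniformly positive;
\item $\alpha(\pm1,0)=0$.
\end{itemize}
Define
\[
L_\fc\Phi=\Big(\zeta\mapsto\la\beta\ba\nabla D\eta,\nabla\zeta\ra+\iint(\mu\Da\phi-\alpha D\phi)\Da\zeta,\quad D\phi-\Da\eta\Big).
\]
Let $L_0$ correspond to $\fc=(\mathrm{Id},1,\nu,0)$. If $\Phi$ is sub-Alfv\'enic and $q=0$ on $I$, its coefficients $\fc(\Phi)$ are admissible and $\cN(\Phi)=L_{\fc(\Phi)}\Phi+(Q(\Phi),0)$. By Lemma \ref{prod},
\begin{equation}\label{pert}
\|(L_\fc-L_{\fc'})\Phi\|_{\cY^\sigma}\lesssim\|\fc-\fc'\|_\cA\|\Phi\|_{\cX^\sigma}\qquad(\sigma=0,\theta)
\end{equation}
for bounded coefficients. Put
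\[
\|\Phi\|_\flat^2=\iint\big(|\nabla\Phi|^2+|\cH\nabla\Phi|^2\big)\la x\ra^{-2}e^{-|s|}.
\]
This is a compact seminorm of $\nabla\Phi\in E^0$, by Rellich's theorem and the $L^6$ bound.

\begin{proposition}\label{lin}
\emph{(i)} If $\fc$ is admissible, then for all $\delta\in[0,1]$ and $\Phi\in\mathring\cX^\theta$,
\[
\|\Phi\|_{\cX^\theta}\le C\big(\|L_\fc\Phi\|_{\cY^\theta}+\|\Phi\|_\flat\big).
\]
The constant $C$ is independent of $\delta$ and is uniform on compact sets of admissible coefficients.

\emph{(ii)} $L_0:\mathring\cX^\theta\to\cY^\theta$ is invertible, and its inverse is bounded uniformly in $\delta$.

\emph{(iii)} If $f\in H^{\theta-1/4}(\R)$ is supported in $\bar I$, then $\|f\|_{H^{\theta-1/4}}\lesssim\||D|^{-1/2}f\|_{H^{\theta+1/4}(I)}$.
\end{proposition}
The proof is in Appendix \ref{B}.

\begin{corollary}\label{fred}
At every sub-Alfv\'enic $\Phi$ with $q=0$ on $I$, the derivative $\cN'(\Phi):\mathring\cX^\theta\to\cY^\theta$ is Fredholm of index zero.
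\end{corollary}
\begin{proof}
By (i), $L_\fc$ has closed range and finite dimensional kernel for all admissible $\fc$. The admissible set is convex, so the index is zero by (ii).

The operator $\cN'(\Phi)-L_{\fc(\Phi)}$ depends continuously on $\Phi$. So it suffices to show that it is compact when $\Phi\in C_c^\infty$. In that case each of its terms, applied to $\Phi'$, contains a factor $c\nabla\Phi'$ or $c\nabla\zeta$ with $c\in C_c^\infty$. The remaining factors are bounded in the dual norm. The map $z\mapsto cz$ is compact from $E^{\pm\theta}$ to $H^{\pm\theta}_xL^2_s$, and the claim follows.
\end{proof}

\subsection{Compactness}
\begin{lemma}\label{comp}
Let $\Phi_n$ be solutions with parameters $(A_n,\delta_n,\nu_n)\to(A,\delta,\nu)$, where $\nu>0$ and either $\delta=0$ or $\delta_n\equiv\delta$. Assume $\|\Phi_n\|_{\cX^\theta}\le K$, $r_n\ge c$ and $|q_n|\le1-c$ for some $c>0$. Then there is a solution $\Phi$ with parameters $(A,\delta,\nu)$ such that, along a subsequence,
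\[
\|\bp_n-\bp\|_\cA+\|\nabla\bp_n-\nabla\bp\|_{\theta_1}+\|D\phi_n-D\phi\|_{\theta_1}\to0,\qquad\cE_n\to\cE .
\]
If $\delta_n\equiv\delta$, then also $\Phi_n\to\Phi$ in $\cX^\theta$.
\end{lemma}
Here $\nabla$ is taken with $\delta_n$ on $\Phi_n$ and with $\delta$ on $\Phi$.

\begin{proof}
Pass to a weak limit $\Phi$. Then $\bp_n\to\bp$ locally uniformly and locally in $H_x^{1/2-\theta}L^2_s$. The functions $D\phi_n$ are bounded in $H^\theta_xL^2_s$, and $\partial_sD\phi_n$ are bounded in $H_x^{\theta-1/2}L^2_s$. Hence $D\phi_n\to D\phi$ in $L^2_{loc}$. Every term of $Q$ contains the factor $D\phi$. So we may pass to the limit in \eqref{N2}, and in \eqref{N1} for $\zeta\in C_c^\infty$. The forces $f_n$ converge weakly in $H^{\theta-1/2}$ and are supported in $\bar I$. Therefore $\Phi$ is a solution.

The traces $r_n(\cdot,0)$ are locally bounded in $H^{\theta+1/4}$, so they converge locally in $H^{1/2-\theta}$. Hence $\cE_n\to\cE$ by \eqref{energy}. Weak convergence together with convergence of the norms gives $(\omega_n,j_n)\to(\omega,j)$ in $L^2(\R^2)$. By \eqref{wj}, $\Delta_{\ba_n}\Phi_n\to\Da\Phi$ in $L^2$, and then $D\phi_n\to D\phi$ in $L^2$ by \eqref{N2}.

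We claim that $\nabla\bp_n\to\nabla\bp$ in $L^2$. If $\delta_n\equiv\delta$, apply \eqref{bern} with $\ba_n$ to $\Phi_n-\Phi$. If $\delta=0$, then $\delta_nD\nabla\Phi_n$ is bounded in $H_x^\theta L^2_s$ and is $O(\delta_n)$ in $H_x^{\theta-1/2}L^2_s$. So it tends to zero in $L^2$. The only other entry of $\nabla^2\Phi_n$ is $\partial_s^2\Phi_n$, which then converges because $\Delta_{\ba_n}\Phi_n$ does.

Interpolation and \eqref{interp} now give the stated convergences. If $\delta_n\equiv\delta$, then \eqref{pert} and Lemma \ref{prod}(iii) give $L_{\fc(\Phi)}(\Phi_n-\Phi)\to0$. Apply Proposition \ref{lin}(i) to $\Phi_n-\Phi-(A_n-A)\Phi_*$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take $\theta$ and $K_0$ from Proposition \ref{apriori} with $A_1=A$. We vary the Alfv\'en number $A'$ over $[0,A]$. Let $\mathcal S$ be the set of all solutions with parameters $(A',0,1)$. It is compact by Proposition \ref{apriori} and Lemma \ref{comp}. So Proposition \ref{lin}(i) holds with one constant $C_*$ for the coefficients of all elements of $\mathcal S$. Define
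\[
\cO=\Big\{(A',\Phi):\ \|\Phi\|_{\cX^\theta}<K,\quad\inf r>\tfrac14,\quad\sup|q|<\tfrac{1+A}2\Big\}.
\]

\textbf{Step 1: A priori estimate.} We claim that for suitable $K$ and $\varrho$, no solution with $0\le\delta\le\varrho$, $|\nu-1|\le\varrho$ and $A'\in[0,A]$ lies on $\partial\cO$.

Let $\Phi_n$ be solutions in $\overline\cO$ with $(\delta_n,\nu_n)\to(0,1)$. By Lemma \ref{comp}, a subsequence converges to an element $\Phi$ of $\mathcal S$. The convergence of $\bp_n$ is uniform, so the last two inequalities in the definition of $\cO$ are strict for large $n$.

Apply Proposition \ref{lin}(i) to $\Phi_n-A_n'\Phi_*$, with parameter $\delta_n$ and with the coefficients $\fc=\fc(\Phi)$ of the limit. We have
\[
L_\fc\Phi_n=(L_\fc-L_{\fc(\Phi_n)})\Phi_n-(Q(\Phi_n),0).
\]
The first term tends to zero by \eqref{pert}. By Lemma \ref{prod}, the second is bounded by
\[
C(\|\bp_n\|_\cA)\,\|D\phi_n\|_{\theta_1}\|\nabla\bp_n\|_{\theta_1}.
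\]
These three norms, and $\|\Phi_n\|_\flat$, converge to their values at $\Phi$, which are bounded in terms of $K_0$. Hence $\limsup\|\Phi_n\|_{\cX^\theta}\le K_1$, where $K_1$ depends on $C_*$ and $K_0$ but \emph{not on $K$}. With $K=K_1+1$, the claim follows by contradiction.

\textbf{Step 2: Existence.} Fix $\delta\in[0,\varrho]$ and $\nu$. Consider the smooth map
\[
(A',\Phi')\mapsto\cN(A'\Phi_*+\Phi'),\qquad\Phi'\in\mathring\cX^\theta,
\]
on the open set determined by $\cO$. It is Fredholm of index zero in $\Phi'$, by Corollary \ref{fred}. Its zero set over $[0,A]$ is compact, by Step 1 and Lemma \ref{comp}.

Fredholm maps are locally proper, so Smale's degree modulo two \cite{Sm} is defined on a neighborhood of this zero set. It does not depend on $A'$, and it vanishes when there are no zeros. At $A'=0$, \eqref{energy}, \eqref{wj} and \eqref{bern} show that $\Phi=0$ is the only zero. The derivative there is the isomorphism $L_0$. So the degree is one, and there is a solution in $\cO$ with $A'=A$.

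\textbf{Step 3: Convergence.} Let $\mathcal P$ consist of the solutions in $\overline\cO$ with parameters $(A,0,\nu)$. It is nonempty by Step 2 and compact by Lemma \ref{comp}. For each $\delta>0$ choose any solution given by Step 2.

If $\delta_n\to0$, Lemma \ref{comp} gives a subsequence and an element of $\mathcal P$ with $\bp_n\to\bp$ uniformly and $\cE_n\to\cE$. The components $\delta_nD\phi_n$ and $\delta_nD\eta_n$ tend to zero, so $(V,G)\to0$ uniformly. Also $(u_n,h_n)\to(u,h)$ uniformly in $(x,s)$. The same holds in $(x,y)$, because $|y_n-y|\le|s|\sup|r_n-r|$, the variables $|y|$ and $|s|$ are comparable, and $(u,h)$ is continuous with a limit at infinity. This proves (i). With \eqref{energy} it also proves the second assertion of (ii).

Clearly $\cE\le C$ on $\cO$. Since $\phi_s=-A$ on the plate, \eqref{interp} and \eqref{bern} give $A\lesssim\cE^{\vartheta/2}K^{1-\vartheta}$. This proves the drag bounds. Part (iii) is contained in Proposition \ref{apriori}. \qed

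\subsection{Proof of Theorem \ref{T2}}
Take $\theta=\frac25$. By Proposition \ref{lin}(ii), the implicit function theorem applies at $(A,\Phi)=(0,0)$ uniformly in $\delta\in[0,1]$. For $A\le A_0$ it gives a solution $\Phi=A\Phi_1+O(A^2)$, which is unique in a ball whose radius is independent of $\delta$. Lemma \ref{comp} and uniqueness at $\delta=0$ give convergence of the whole family, as in Step 3.

At $\delta=0$ the force is $f=Af_1+O(A^2)$, where $f_1$ is the force of $\Phi_1$. By \eqref{symb} below,
\[
(2\sqrt2\,\nu^{3/4})^{-1}|D|^{-1/2}f_1=-1\quad\text{on }I.
\]
The kernel of $|D|^{-1/2}$ is $(2\pi|x|)^{-1/2}$. We use the classical identity
\[
\int_I|x-t|^{-1/2}(1-t^2)^{-1/4}dt=\pi\sqrt2\qquad(x\in I).
\]
It gives $f_1=-2\sqrt2\,\nu^{3/4}\pi^{-1/2}(1-x^2)^{-1/4}$. The limiting drag is $-\la f,r\ra=-A\int_If_1+O(A^2)$, which is the stated value. \qed

\appendix
\section{A priori estimates for the boundary layer system}\label{A}
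We prove Proposition \ref{apriori}. Let $\delta=0$, $\nu=1$ and $\theta>\frac38$. All functions and test functions are even in $s$. Constants depend only on $A_1$ and, in the last step, on $\theta$.

Equation \eqref{N2} says $D\phi=-h_s$. Put $z=h\zeta_s$ in \eqref{N1}, and let $f_0=rf$. The system becomes
\begin{equation}\label{cons}
Dq=-h_{ss},\qquad-\la D\beta,z\ra+\iint h^2q_sz_s=\la f_0,z(\cdot,0)\ra\quad(z\in E^0).
\end{equation}
Let $w^\pm=h\pm u$ and $k^\pm=w^\mp/h^2$, so that $hk^\pm=1\mp q$. The two equations combine into
\begin{equation}\label{els}
\sum_\pm\Big(\mp\la k^\pm Dw^\pm,z^\pm\ra+\iint w^\pm_sz^\pm_s\Big)=\big\la f_0,\,r(z^+-z^-)(\cdot,0)\big\ra .
\end{equation}
The right side vanishes when $z^+=z^-$ on the plate. Products and chain rules here and below are justified by mollification in $x$ and Lemma \ref{prod}.

\textbf{Step 1: Maximum principle.} Let $z\in E^0\cap L^\infty$ have compact support and let $\chi=\chi(x)$ be smooth. Testing $Dq=-h_{ss}$ with $\chi z^2$ gives
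\begin{equation}\label{key}
\mp\la k^\pm Dz,h\chi z\ra+\iint z_s(h\chi z)_s=\iint\chi hz_s^2\pm\frac12\iint(1\mp q)\chi'z^2 .
\end{equation}
For $c>1+A$, take $z^\pm=h(w^\pm-c)_+$ in \eqref{els}. These functions have compact support, and they agree on the plate because $u=0$ there. By \eqref{key} with $\chi=1$, they vanish. The lower bound is proved in the same way. Thus $1-A\le w^\pm\le1+A$, and $k^\pm$ is bounded above and below.

\textbf{Step 2: Regularity off the plate.} We use the following fact. Let $k$ be bounded above and below, and $C^\sigma$ in $x$ uniformly in $s$, with $\sigma>\frac12-\theta$. If $z\in E^\theta$ and $\pm kDz-z_{ss}=R\in L^2$, then
\begin{equation}\label{mr}
\|Dz\|_0+\|z_{ss}\|_0\le C(\inf k,\sup k)\,\|R\|_0 .
\end{equation}
To see this, let $J_\tau$ be a mollifier in $x$. Its kernel shows that $[J_\tau,k]$ is $O(\tau^\sigma)$ on $L^2(\R)$ and is uniformly bounded from $L^2$ to $B^\sigma_{2,\infty}$. By interpolation and duality, $[J_\tau,k]Dz\to0$ in $L^2$. Apply $J_\tau$ to the equation and multiply by $DJ_\tau z$. The diffusion term integrates to zero, and \eqref{mr} follows.

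Since $\theta-\frac14>\frac12-\theta$, we may apply \eqref{mr} to cut-offs of $w^\pm$. With Schauder's estimates, this shows that $\mp k^\pm Dw^\pm=w^\pm_{ss}$ holds classically off the plate. So $w^+$ solves a backward equation and $w^-$ a forward one. The maximum principle and the limits at infinity give
\begin{equation}\label{flat}
w^+\equiv1+A\quad(x\ge1),\qquad w^-\equiv1-A\quad(x\le-1).
\end{equation}
In particular $w^+(-1,0)=1-A$. If $A>0$, the strong maximum principle gives $1-A<w^+<1+A$ for $x<-1$, that is, $0<u<A$. The region $x>1$ is symmetric.

\textbf{Step 3: H\"older estimate.} We show that $w^\pm$ are bounded in the parabolic H\"older class of some exponent $\varkappa=\varkappa(A_1)\in(0,\frac12]$. Over $\bar I$, let $W=w^+$ for $s\ge0$ and $W=w^-$ for $s\le0$. This function is continuous. Let $Q_\rho=\{|x|<\rho^2,\ |s|<\rho\}$ and
\[
\Theta(x,s)=e^{-M(9x^2+(s-2)^2)}-e^{-8M}.
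\]
For large $M$ we have $\Theta_{ss}\ge k^\pm|\Theta_x|$ on $Q_1$. Also $\Theta<1$ everywhere, $\Theta<0$ on the sides $x=\pm1$ and $s=-1$ of $Q_1$, and $\Theta\ge c_1>0$ on $Q_{1/2}$.

\emph{Interior points of the plate.} Translate and rescale so that $Q_2$ lies over $I$, and normalize $W$ to have range $[0,1]$ there. Replacing $W$ by $1-W$ if necessary, assume $W(3,1)\ge\frac12$. The Krylov--Safonov Harnack inequality \cite[Ch.~VII]{Li} for $w^+$ gives $W\ge c_2>0$ on $\{|x|\le1,\ s=1\}$. Hence $z=(c_2\Theta-W)_+$ vanishes near $\partial Q_1$.

Test \eqref{els} with $z^\pm=h\,z(x,\pm|s|)$. The same expression with $\Theta(x,\pm|s|)$ in place of $w^\pm$ is nonpositive, since the two terms on $s=0$ cancel. Subtracting and using \eqref{key}, we get $z=0$. Thus $W\ge c_1c_2$ on $Q_{1/2}$, and the oscillation has decreased by a fixed factor.

\emph{The trailing edge.} Move the edge to $x=0$. By \eqref{flat}, $W$ equals its maximum on $\{x\ge0,\ s\ge0\}$. Normalize it to have range $[0,1]$ on $Q_2\cap\{x\le0\}$. Harnack's inequality again gives $W\ge c_2$ on $\{-1\le x\le0,\ s=1\}$, with $c_2\le1$.

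Repeat the comparison on $Q_1\cap\{x<0\}$. This time multiply the test functions by a nonincreasing $\chi(x)$ that drops from $1$ to $0$ just to the left of $x=0$. For $s\ge0$, $z$ vanishes where $\chi'\ne0$. For $s\le0$, the last term of \eqref{key} is nonnegative. So $W\ge c_1c_2$ on $Q_{1/2}\cap\{x\le0\}$. The leading edge is symmetric.

Iterating these decay estimates bounds a H\"older norm of $W(\cdot,0)$ on $\bar I$. On $\bar I\times\R_+$, $w^-$ then solves a forward Dirichlet problem with H\"older boundary data and, by \eqref{flat}, constant initial data. For $x\ge1$ it solves a Cauchy problem. The boundary H\"older estimates of \cite[Ch.~VII]{Li} give the claim for $w^-$, and likewise for $w^+$.

The exponent $\varkappa$ does not depend on $\theta$. We now fix $\theta>\max(\frac38,\frac12-\frac\varkappa2)$.

\textbf{Step 4: Energy estimate.} Here $\cE=\iint h(u_s^2+h_s^2)=-A\la f_0,1\ra$. In \eqref{cons}, take a fixed $z\in C_c^\infty$ equal to $1$ near the plate. By Step 1, $\cE\le C(1+\cE^{1/2})$. So $\|w^\pm_s\|_0\le C$, and $\||D|^{1/2}q\|_0^2\le\|D\phi\|_0\|q_s\|_0\le C$.

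Next let $z_1=\cH(\beta-1+A^2)$, and take $z=z_1-\partial_sT(z_1(\cdot,0))$ in \eqref{cons}. This function vanishes on $s=0$. By \eqref{trace},
\[
\||D|^{1/2}\beta\|_0^2\le C\big(1+\||D|^{1/2}\beta\|_0^{3/2}\big).
\]
Since $h=\beta/(1-q^2)$, we obtain $[w^\pm-(1\pm A)]_0\le C$. Then \eqref{cons} gives $\|f_0\|_{\dot H^{-1/4}}\le C$.

\textbf{Step 5: Estimate in $\cX^\theta$.} In the equation for $w^\pm$, change the variable $x$ to
\[
t=\int_0^x\frac{dx'}{k^\pm(x',0)}.
\]
These two maps are uniformly bi-Lipschitz, so they preserve $E^0$, $E^\theta$ and $\dot H^{1/4}$. \emph{They coincide on $I$}, where $k^+=k^-=r$. Let $\tilde f$ be the push-forward of $f_0$ and let $\tilde k^\pm=k^\pm/k^\pm(\cdot,0)$. Then \eqref{els} becomes
\[
\mp\tilde k^\pm\partial_tw^\pm-w^\pm_{ss}=\pm\tilde f\otimes\delta_{s=0},\qquad|\tilde k^\pm-1|\le C|s|^\varkappa .
\]
We have $\|\tilde f\|_{\dot H^{-1/4}}\le C$, and the equation shows that $\tilde f\in H^{\theta-1/4}$.

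Let $w_*^\pm$ solve the same equations with $\tilde k^\pm=1$. Their Fourier transforms in $t$ are $\pm\hat{\tilde f}\,e^{-\lambda_\pm|s|}/(2\lambda_\pm)$, where $\lambda_\pm=(\mp i\xi)^{1/2}$. With $\sigma=\frac14-\frac\varkappa2$, Plancherel's theorem gives
\[
[w_*^\pm]_0\le C,\qquad\||s|^\varkappa\partial_tw^\pm_*\|_0\le C\|\tilde f\|_{H^\sigma}.
\]
The remainders $z^\pm=w^\pm-(1\pm A)-w_*^\pm$ are bounded in $E^0$. By \eqref{mr},
\begin{equation}\label{rem}
\|\partial_tz^\pm\|_0+\|z^\pm_{ss}\|_0\le C\|\tilde f\|_{H^\sigma}.
\end{equation}
So their traces are bounded in $H^{3/4}_{loc}$ by $C(1+\|\tilde f\|_{H^\sigma})$.

On the plate $w^+=w^-$, which means
\[
2^{-1/2}|\partial_t|^{-1/2}\tilde f=-2A-(z^+-z^-)(\cdot,0).
\]
The length of the plate in the variable $t$ is bounded above and below. So Proposition \ref{lin}(iii), rescaled, gives
\[
\|\tilde f\|_{H^{\theta-1/4}}\le C(1+\|\tilde f\|_{H^\sigma}).
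\]
Since $\sigma<\theta-\frac14$, interpolation with $H^{-1/4}$ bounds the left side by a constant. This bounds $w_*^\pm$ in $E^\theta$, and \eqref{rem} does the same for $z^\pm$. Lemma \ref{prod}(iv) and $D\phi=-h_s$ now give $\|\Phi\|_{\cX^\theta}\le K_0$. \qed

\section{Proof of Proposition \ref{lin}}\label{B}
Write $L_\fc\Phi=F=(F_1,F_2)$, $\|\Phi\|_{(\sigma)}=\|\Phi\|_{\cX^\sigma}$ and $N_\sigma=\|\nabla^2\Phi\|_\sigma+\|D\phi\|_\sigma$. Suppose first that the coefficients are smooth and constant outside a compact set, and that $|\alpha(\pm1,0)|<\epsilon_0$. We prove
\begin{equation}\label{two}
\|\Phi\|_{(0)}\le C_0\|F\|_{\cY^0}+C_1\|\Phi\|_\flat,\qquad
\|\Phi\|_{(\theta)}\le C_0\|F\|_{\cY^\theta}+C_1\|\Phi\|_{(0)} .
\end{equation}
Here $C_0$ and $\epsilon_0$ depend only on $\theta$ and on the lower bounds and $\cA$-norms of the coefficients. The constant $C_1$ may depend on their derivatives and supports. No constant depends on $\delta$.

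This suffices for (i). An admissible $\fc$ is a limit in $\cA$ of such coefficients. By \eqref{pert}, the error can be absorbed in each inequality of \eqref{two} separately. The same holds for all coefficients near $\fc$.

\textbf{Step 1: The energy level.} Integration by parts gives
\begin{align}
\la\beta\ba\nabla D\eta,\nabla\zeta\ra&=\iint\Big(\big(\beta\Da\eta+\dv(\beta\ba)\cdot\nabla\eta\big)D\zeta-D(\beta\ba)\nabla\eta\cdot\nabla\zeta\Big),\label{i1}\\
\iint\alpha D\phi\,\Da\phi&=\iint\Big(\tfrac12D(\alpha\ba)\nabla\phi\cdot\nabla\phi-D\phi\,\dv(\alpha\ba)\cdot\nabla\phi\Big).\label{i2}
\end{align}
Take $\zeta=\phi$ and use $D\phi=\Da\eta+F_2$. The main terms are $\iint(\beta|\Da\eta|^2+\mu|\Da\phi|^2)$. With \eqref{bern},
\begin{equation}\label{e1}
N_0^2\le C_0\|F\|_{\cY^0}\|\Phi\|_{(0)}+C_1\|\Phi\|_\flat\|\Phi\|_{(0)} .
\end{equation}

Next take $\zeta=(1-T\gamma)\cH\eta$, which has $\gamma\zeta=0$. Put $\Gamma=\cH\nabla\eta$, so that $\nabla D\eta=|D|\Gamma$. The singular integral formula for $|D|$ gives, as in \cite{CC},
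\[
\la\beta\ba|D|\Gamma,\Gamma\ra\ge C_0^{-1}\||D|^{1/2}\Gamma\|_0^2+\frac12\iint\big(|D|(\beta\ba)\big)\Gamma\cdot\Gamma .
\]
The last integral is $O(C_1\|\Phi\|_\flat^2)$, because $|D|(\beta\ba)$ is $O(\la x\ra^{-2})$ and has bounded support in $s$. By \eqref{trace}, $\|T\gamma\cH\eta\|_{\cZ^0}^2\lesssim N_0\|\Phi\|_{(0)}$. Bounding the other terms by Lemma \ref{prod}(ii), we get
\begin{equation}\label{e2}
\||D|^{1/2}\nabla\eta\|_0^2\le C_0\big(\|F\|_{\cY^0}\|\Phi\|_{(0)}+N_0^{1/2}\|\Phi\|_{(0)}^{3/2}\big)+C_1\|\Phi\|_\flat^2 .
\end{equation}
By Young's inequality, \eqref{e1} and \eqref{e2} give the first estimate in \eqref{two}.

\textbf{Step 2: The gain of $\theta$ derivatives.} Choose smooth functions, even in $s$, with $\chi_+^2+\chi_-^2+\chi_1^2+\chi_2^2=1$ and the following properties:
\begin{itemize}
\item $\chi_\pm$ is supported in a small neighborhood of $(\pm1,0)$ on which $|\alpha|\le\epsilon_0$;
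\item $\chi_1\in C_c^\infty(I\times\R)$;
\item $\chi_2$ vanishes near the plate and equals $1$ outside a compact set.
\end{itemize}
Pair $\chi_\pm$ with the multiplier $\fm=(1\pm D)^{2\theta}$, and pair $\chi_1,\chi_2$ with $\fm=\la D\ra^{2\theta}$. In every case
\begin{equation}\label{sector}
\operatorname{Re}\fm(\xi)\ge\cos(\pi\theta)\la\xi\ra^{2\theta},\qquad\cos(\pi\theta)>0.
\end{equation}

For each pair we use the test function $\zeta=\chi\fm(\chi\phi)$. It satisfies $\gamma\zeta=0$ on $I$. For $\chi_1$ and $\chi_2$ this is clear. The function $\chi_+\gamma\phi$ is supported in $[1,\infty)$. The kernel of $(1+D)^{2\theta}$ is supported in $[0,\infty)$, so it preserves this property. The case of $\chi_-$ is symmetric.

Write $\simeq$ for equality up to $O(C_1\|\Phi\|_{(0)}\|\Phi\|_{(\theta)})$. Two kinds of terms are of this size.
\begin{itemize}
\item The commutator of $\fm$ with a coefficient or a cut-off has order $2\theta-1$, so it maps $L^2$ into $H^{-\theta}_xL^2_s$.
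\item When a derivative falls on a coefficient or a cut-off, the result contains $\phi$ or $\nabla\Phi$ times a compactly supported function. The local $H^{1/2}_xL^2_s$ norms of $\phi$ and $\nabla\Phi$ are bounded by $\|\Phi\|_{(0)}$. Also $\theta<\frac12$, and the kernel of $\fm$ decays exponentially.
\end{itemize}
In particular $\|\zeta\|_{\cZ^{-\theta}}\le C_0\|\Phi\|_{(\theta)}+C_1\|\Phi\|_{(0)}$, and \eqref{i1} gives
\[
F_1[\zeta]\simeq\la\beta\chi\Da\eta,\fm\chi(\Da\eta+F_2)\ra+\la\mu\chi\Da\phi,\fm\chi\Da\phi\ra-\la\alpha\chi D\phi,\fm\chi\Da\phi\ra .
\]

Write $\beta$ as $\frac12\inf\beta$ plus the square of a smooth function, and do the same for $\mu$. Commute and use \eqref{sector}. Up to negligible terms, the first two pairings are then at least
\[
C_0^{-1}\|\chi\Da\Phi\|_\theta^2-C_0\|F_2\|_\theta\|\Phi\|_{(\theta)}.
\]
For $\chi_1$ and $\chi_2$ the third pairing is $\simeq0$, by \eqref{i2} applied to $\la D\ra^\theta(\chi\phi)$. For $\chi_\pm$ it is at most $C_0\epsilon_0\|\Phi\|_{(\theta)}^2$, up to negligible terms.

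Sum over the four pairs, apply \eqref{bern} to $\la D\ra^\theta\Phi$, and use $D\phi=\Da\eta+F_2$. This gives
\[
N_\theta^2\le C_0\big(\|F\|_{\cY^\theta}\|\Phi\|_{(\theta)}+\epsilon_0\|\Phi\|_{(\theta)}^2\big)+C_1\|\Phi\|_{(0)}\|\Phi\|_{(\theta)} .
\]
Finally take $\zeta=(1-T\gamma)\la D\ra^{2\theta}\cH\eta$. The argument for \eqref{e2}, applied to $\la D\ra^\theta\eta$, gives
\[
\||D|^{1/2}\nabla\eta\|_\theta^2\le C_0\big(\|F\|_{\cY^\theta}\|\Phi\|_{(\theta)}+N_\theta^{1/2}\|\Phi\|_{(\theta)}^{3/2}\big)+C_1\|\Phi\|_{(0)}\|\Phi\|_{(\theta)} .
\]
For small $\epsilon_0$, these two inequalities give the second estimate in \eqref{two}. This proves (i).

\textbf{Step 3: Constant coefficients.} For $L_0$, Step 1 holds with $C_1=0$. So \eqref{two} gives the uniform bound in (ii), and it remains to prove surjectivity.

Let $\ell$ be the frequency in $s$ and let $\rho=\delta^2\xi^2+\ell^2$. Without the plate, the system is solved by
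\[
\hat\phi=\frac{\hat F_1-i\xi\hat F_2}{\xi^2+\nu\rho^2},\qquad\rho\hat\eta=\frac{\nu\rho^2\hat F_2-i\xi\hat F_1}{\xi^2+\nu\rho^2}.
\]
For $\sigma=0,\theta$, these formulas map $(\cZ^{-\sigma})^*\times H_x^\sigma L^2_s$ into $\cX^\sigma$. The data $F=(\la f,\gamma\,\cdot\ra,0)$ produce the trace $\gamma\phi=\kappa(D)f$, where
\begin{equation}\label{symb}
\kappa(\xi)=\frac1{2\pi}\int\frac{\ell^2\,d\ell}{\xi^2+\nu\rho^2}\asymp\frac1\lambda,\qquad\kappa(\xi)=\frac{|\xi|^{-1/2}}{2\sqrt2\,\nu^{3/4}}\quad\text{if }\delta=0 .
\end{equation}
Given $F\in\cY^\theta$, extend $F_1$ to $\cZ^0$ and solve without the plate. Then apply the Lax--Milgram theorem on $\{f:\operatorname{supp}f\subset\bar I,\ \int|\hat f|^2/\lambda<\infty\}$ to find a force that cancels the trace on $I$. This gives a solution $\Phi\in\mathring\cX^0$.

To see that $\Phi\in\cX^\theta$, repeat Step 2 with $\la\xi\ra$ replaced by $\la\xi\ra/\la\tau\xi\ra$ and $1\pm i\xi$ replaced by $(1\pm i\xi)/(1\pm i\tau\xi)$, where $0<\tau\le1$. These multipliers are bounded, so the argument applies to $\Phi\in\cX^0$. They have the same support property, and they satisfy the analogue of \eqref{sector} and the same commutator bounds, uniformly in $\tau$. Letting $\tau\to0$ proves (ii).

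For (iii), take $\delta=0$ and $\nu=1$. Let $\Phi$ be the solution produced by the force $f$, and let $g\in H^{\theta+1/4}(\R)$ extend $\gamma\phi|_I$. Applying (ii) to $\Phi-(Tg,0)$ gives $\|\Phi\|_{(\theta)}\lesssim\|g\|_{H^{\theta+1/4}}$. By \eqref{trace}, $\|f\|_{H^{\theta-1/4}}\lesssim\|\Phi\|_{(\theta)}$. \qed

\section{Proof of Lemma \ref{prod}}\label{C}
Let $d_\tau v=v(\cdot+\tau,\cdot)-v$. For every real $\sigma$,
\begin{equation}\label{slice}
\sup_s\int|\xi|^{1/2}\la\xi\ra^{2\sigma}|\hat v(\xi,s)|^2d\xi\lesssim\||D|^{1/2}v\|_\sigma\|v_s\|_\sigma .
\end{equation}

(i) The $L^6$ bound is the parabolic Sobolev inequality. The $L^4$ bound is \eqref{slice} with $\sigma=0$, and the H\"older bound is \eqref{slice} with $\sigma=\theta$. Together with $\|v(\cdot,s)-v(\cdot,s')\|_{L^2}\le|s-s'|^{1/2}\|v_s\|_0$, the H\"older bound gives equicontinuity. Decay at infinity follows by density.

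Take $\frac14<\sigma<\theta$ in \eqref{slice}, and interpolate $\|v_s\|_\sigma$ between $\|v_s\|_0$ and $\|v_s\|_\theta$. This bounds the first two terms of $\|v\|_\cA$. For the third,
\[
\|d_\tau v\|_{L^3}\lesssim\|v\|_{L^\infty}^{1/3}\big(\min(|\tau|^{1/2},|\tau|^{1/2+\theta})\,[v]_\theta\big)^{2/3}.
\]
The square of the right side is integrable against $d\tau/\tau^2$, because $\theta>\frac14$.

(ii) Functions in $L^\infty\cap\dot H^{1/2}(\R)$ are multipliers on $H^\sigma(\R)$ for $|\sigma|<\frac12$. Using this for each $s$ gives the first estimate. Next, $\|z\,d_\tau c\|_{L^2}\le\|z\|_{L^6}\|d_\tau c\|_{L^3}$ gives
\begin{equation}\label{mult}
\||D|^{1/2}(cz)\|_0\lesssim\|c\|_\cA[z]_0 .
\end{equation}
This proves the second estimate for $\sigma=0$. For $\sigma=\theta$, split $z=z_l+z_h$ at frequency $|\xi|=1$. Since $[z_l]_0\lesssim[z]_{-\theta}$, \eqref{mult} handles $z_l$. For $z_h$, use $\|Dv\|_{\theta-1/2}\lesssim[v]_\theta$, $\|z_h\|_{1/2-\theta}\lesssim[z]_{-\theta}$ and the first estimate.

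(iii) By \eqref{slice}, $z_l(\cdot,s)$ is bounded in $L^4$ and $z_h(\cdot,s)$ is bounded in $H^{1/4-\theta}$, uniformly in $s$. On the line, the product of two $H^{\theta_1}$ functions lies in $L^{4/3}$ and in $H^{2\theta_1-1/2}=H^{\theta-1/4}$. Integrate in $s$ and use the Cauchy--Schwarz inequality.

(iv) The norms of order $\frac12$ and $\frac12+\theta$ in $x$ are given by first differences, so Lipschitz functions preserve them. The $s$-derivative is estimated by the chain rule and (ii). The multiplier property follows from \eqref{mult} and
\[
\|c_sz\|_0\lesssim\|c_s\|_\theta\sup_s\|z(\cdot,s)\|_{L^4}.\qquad\qed
\]

\begin{thebibliography}{99}
\bibitem{CC} A. C\'ordoba, D. C\'ordoba, A pointwise estimate for fractionary derivatives with applications to partial differential equations, Proc. Natl. Acad. Sci. USA 100 (2003).
\bibitem{DJL1} S. Ding, Z. Ji, Z. Lin, Validity of Prandtl layer theory for steady magnetohydrodynamics over a moving plate with nonshear outer ideal MHD flows, arXiv:2009.06247.
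\bibitem{DJL2} S. Ding, Z. Ji, Z. Lin, Global-in-$x$ stability of Prandtl layer expansions for steady magnetohydrodynamics flows over a moving plate, arXiv:2203.00380.
\bibitem{DLX} S. Ding, Z. Lin, F. Xie, Verification of Prandtl boundary layer ansatz for the steady electrically conducting fluids with a moving physical boundary, arXiv:2001.00324.
\bibitem{El} W. M. Els\"asser, The hydromagnetic equations, Phys. Rev. 79 (1950) 183.
\bibitem{Es} G. I. Eskin, Boundary value problems for elliptic pseudodifferential equations, Amer. Math. Soc., 1981.
\bibitem{FGLT} M. Fei, C. Gao, Z. Lin, T. Tao, Prandtl--Batchelor flows on a disk, Comm. Math. Phys. 397 (2023).
\bibitem{GLZ} C. Gao, Z. Lin, J. Zhao, Prandtl--Batchelor and flux-expulsion selection for steady MHD flows in a disk, arXiv:2608.05994.
\bibitem{GZ} C. Gao, L. Zhang, On the steady Prandtl boundary layer expansions, Sci. China Math. 66 (2023).
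\bibitem{GM} D. G\'erard-Varet, Y. Maekawa, Sobolev stability of Prandtl expansions for the steady Navier--Stokes equations, Arch. Ration. Mech. Anal. 233 (2019) 1319--1382.
\bibitem{Gr} H. P. Greenspan, Flat plate drag in magnetohydrodynamic flow, Phys. Fluids 3 (1960) 581.
\bibitem{GC} H. P. Greenspan, G. F. Carrier, The magnetohydrodynamic flow past a flat plate, J. Fluid Mech. 6 (1959) 77--96.
\bibitem{GI} Y. Guo, S. Iyer, Validity of steady Prandtl layer expansions, Comm. Pure Appl. Math. 76 (2023).
\bibitem{GN} Y. Guo, T. Nguyen, Prandtl boundary layer expansions of steady Navier--Stokes flows over a moving plate, Ann. PDE 3 (2017).
\bibitem{Ha} H. Hasimoto, Magnetohydrodynamic wakes in a viscous conducting fluid, Rev. Mod. Phys. 32 (1960) 860.
\bibitem{HLY} Y. Huang, C.-J. Liu, T. Yang, Local-in-time well-posedness for compressible MHD boundary layer, arXiv:1803.06681.
\bibitem{IM} S. Iyer, N. Masmoudi, Global inviscid limit of 2D, stationary Navier--Stokes and stability of Prandtl expansions, 2026.
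\bibitem{Ka} S. Kaplan, Abstract boundary value problems for linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 20 (1966).
\bibitem{Li} G. M. Lieberman, Second order parabolic differential equations, World Scientific, 1996.
\bibitem{LXY1} C.-J. Liu, F. Xie, T. Yang, MHD boundary layers theory in Sobolev spaces without monotonicity I: well-posedness theory, Comm. Pure Appl. Math. 72 (2019) 63--121.
\bibitem{LXY2} C.-J. Liu, F. Xie, T. Yang, Justification of Prandtl ansatz for MHD boundary layer, SIAM J. Math. Anal. 51 (2019) 2748--2791.
\bibitem{LYZ} C.-J. Liu, T. Yang, Z. Zhang, Validity of Prandtl expansions for steady MHD in the Sobolev framework, arXiv:2104.04253.
\bibitem{RS} G. E. H. Reuter, K. Stewartson, A nonexistence theorem in magnetofluid dynamics, Phys. Fluids 4 (1961).
\bibitem{Sm} S. Smale, An infinite dimensional version of Sard's theorem, Amer. J. Math. 87 (1965) 861--866.
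\end{thebibliography}
\end{document}
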